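\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}
\setlist[enumerate]{leftmargin=2em}
\setlist[itemize]{leftmargin=1.8em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\rd}{\partial}
\newcommand{\bbR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\avg}[1]{\langle#1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Continuation of dust past shell crossing for Einstein--Vlasov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat spherically symmetric dust, away from the center, as a measure-valued solution of the Einstein--Vlasov system. We prove that it has a unique local continuation past every first shell-crossing singularity, and that smooth Einstein--Vlasov solutions converge to this continuation as the velocity dispersion vanishes. No genericity or smallness is assumed. A weak continuation exists until the area radius reaches zero.
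\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Einstein--Vlasov system in spherical symmetry, with distribution functions that are only measures. We write the metric as $e^{2\phi}(-dt^2+dx^2)+r^2g_{S^2}$, and set $\rd_\pm=\rd_t\pm\rd_x$, $\Box=\rd_+\rd_-$, $r_\pm=\rd_\pm r$, and so on. The matter consists of spherical shells of particles. A shell has position $X(t)$, rapidity $\chi(t)$, velocity $V=\tanh\chi$, and constant angular momentum $\ell\ge0$ per unit rest mass. The rest mass is a finite measure $\nu$ on the set of shells. With
\[
\mu=\sqrt{1+\ell^2/r^2},\qquad \avg{F}=\int F\,\sech\chi\;\delta_{x=X(t)}\,d\nu ,
\]
the system consists of the evolution equations
\begin{equation}\label{eq:EV}\tag{EV}
\left\{
\begin{aligned}
&\tfrac12\Box r^2=-e^{2\phi}+e^{\phi}\avg{\mu},\\
&r^2\Box\phi=e^{2\phi}+r_+r_--e^{\phi}\avg{2\mu-\mu^{-1}},\\
&\dot X=V,\qquad \dot\chi=-(\rd_x+V\rd_t)(\phi+\log\mu),
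\end{aligned}
\right.
\end{equation}
and the constraints
\begin{equation}\label{eq:C}\tag{C}
r\,\rd_\pm r_\pm-2r\phi_\pm r_\pm+e^{\phi}\avg{\mu e^{\mp2\chi}}=0 .
\end{equation}
This is the usual double null system (\cite{DR1,DR2}), with the Vlasov equation written along its characteristics. We put $U=(\phi,\log r)$ and let $f_t$ be the image of $\nu$ under $(X(t),\chi(t),\ell)$. The initial data are $(U,U_\pm)|_{t=0}$ and $f_0$.

For $p=(t_p,x_p)$, let $\Delta_p=\{0\le t<t_p-|x-x_p|\}$ be the triangle with apex $p$. A \emph{weak solution} on $\Delta_p$ consists of a Lipschitz function $U$ and a family of shells starting on the base, with $\chi,\dot\chi,\ell$ uniformly bounded, such that:
\begin{itemize}
\item the two wave equations and \eqref{eq:C} hold in the sense of distributions;
\item each shell satisfies $\dot X=V$, and for almost every $t$ before it leaves $\Delta_p$, the number $\dot\chi(t)$ lies between the essential lower and upper limits of $-(\rd_x+V\rd_t)(\phi+\log\mu)(t,x)$ as $x\to X(t)$.
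\end{itemize}
The traces of $U_\pm$ on every time slice exist, see Appendix \ref{app:field}. Solutions with the same $(U,f)$ are identified. A weak solution on a union of triangles $\mathcal D$ is a pair $(U,f)$ which is a weak solution on $\Delta_p$ for each $p\in\mathcal D$.

Dust is the case of a single stream with $\ell=0$. In terms of proper time $\tau$ and a shell label $a$, it is given by the Lema\^itre--Tolman--Bondi metric $-d\tau^2+Y^2da^2+R^2g_{S^2}$ and the density $m/(4\pi R^2Y)$, where
\begin{equation}\label{eq:LTB}
R_{\tau\tau}=-\frac{\mathcal M}{R^2},\qquad Y_{\tau\tau}=\frac{2\mathcal M}{R^3}Y-\frac{m}{R^2},\qquad R_a=\Gamma Y .
\end{equation}
Here $m\ge0$, $\mathcal M$, $\Gamma$ are smooth functions of $a$, with $d\nu=m\,da$, $\mathcal M'=\Gamma m$ and $R_\tau^2=\Gamma^2-1+2\mathcal M/R$. The functions $R,Y$ stay smooth while $R>0$. However, where $Y$ vanishes and $m>0$, the density and the curvature blow up.

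We fix such a solution and a compact spacelike radial segment $B\subset\{R>0,Y>0\}$. We parametrize $B$ by a variable $x$ increasing with $a$, set $t=0$ on $B$, and extend $x\pm t$ as constants along the radial light rays $d\tau/da=\mp Y$. This gives the \emph{dust data} for \eqref{eq:EV}. We make the standard assumption $r_-<0$ on $B$, and write $\Delta$ for the triangle with base $B$.

A \emph{first shell crossing} is a set $\{\tau_*\}\times I_*$, with $I_*$ a point or a compact interval, on which $Y=0$ and $R>0$, and whose past is regular. By the latter we mean that the two past light rays from it reach the interior of $B$, and that $R,Y>0$ at all other points of the closed region $\mathcal P$ which they enclose with $B$. In the $(t,x)$ plane, a first shell crossing is a single point $p\in\Delta$.

Our main result says that the evolution is uniquely determined beyond such a point.

\begin{theorem}\label{thm:main}
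Let $p$ be a first shell crossing. There is $p'\in\Delta$ with $p\in\Delta_{p'}$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The dust data have exactly one weak solution $(U,f)$ on $\Delta_{p'}$. It agrees with the dust on $\Delta_p$ and satisfies $U\in W^{2,1}$. At each time slightly after $t_p$, there is an open interval of $x$ in which every point is occupied by at least three shells with different velocities.
\item Take any smooth data on $B$ satisfying the constraints, such that $(U^k,U^k_\pm)\to(U,U_\pm)$ uniformly on $B$ and $f^k_0\to f_0$ weakly, with supports in a fixed compact set. For large $k$ the smooth solutions exist on $\Delta_{p'}$. Moreover, $U^k\to U$ uniformly and in $W^{1,s}(\Delta_{p'})$ for all $s<\infty$, and $f^k_t\to f_t$ weakly on each slice.
\end{enumerate}
\end{theorem}

For existence alone, later crossings cause no obstruction either.

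\begin{theorem}\label{thm:global}
The dust data have a weak solution on a relatively open union of triangles $\mathcal D\subset\Delta$ containing the interior of $B$, with the following property. Every outgoing ray $\{x-t=\mathrm{const}\}$ either stays in $\mathcal D$ until it leaves $\Delta$, or has $\inf r=0$ along its part in $\mathcal D$.
\end{theorem}

\begin{remark}
Some comments on the scope of these results are in order.
\begin{itemize}
\item Uniqueness holds with no assumption on the density of the competing solution. Its shells may split, or gather into atoms. Since $U\in W^{2,1}$, the solution in Theorem \ref{thm:main} has integrable curvature and contains no thin shell.
\item No nondegeneracy is required, and a whole interval of shells may meet at $p$. The transversality that we need follows from the attractive sign of gravity (Lemma \ref{lem:dust}).
\item We prove uniqueness only on $\Delta_{p'}$, and we do not know whether it holds on all of $\mathcal D$. We also say nothing about the center, where dust can form naked singularities of another kind \cite{Chr}.
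\end{itemize}
\end{remark}

\subsection{Motivation for studying shell crossing}

Yodzis, Seifert and M\"uller zum Hagen \cite{YSM} showed that shell crossings develop from regular data and can be visible from infinity. They are usually not counted as violations of cosmic censorship, on the grounds that collisionless particles should simply pass through one another. To justify this, one has to show that a multi-stream continuation exists, that the data determine it, and that it describes matter with a small velocity dispersion. Theorem \ref{thm:main} gives these three statements.

The difficulty is that the density is unbounded at the crossing and on the caustics which follow, so the Christoffel symbols are not Lipschitz. We use the idea of Jeong and Tae \cite{JT} for the Vlasov--Poisson equation. They observed that both the a priori estimate and the uniqueness argument need the density only after integration in time, and that this integral is improved by \emph{velocity averaging}. The $L^2$ averaging lemma \cite{GLPS} which they use does not apply to a measure carried by a curve, but its mechanism does. Two shells with relative velocity $w$ stay within distance $\delta$ for a time of order $\delta/w$, and few shells have small $w$. We find that the mass within distance $\delta$ of a given shell is $O(\delta\log\frac1\delta)$ after integration in time (Lemma \ref{lem:avg}). At a fixed time it can be of order one.

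\subsection{Previous works on continuation}

Caustics in relativistic dust were studied by Papapetrou and Hamoui \cite{PH}, and Newman \cite{New} showed that the metric extends continuously through a shell crossing. Extensions by superposed dust streams were proposed and analyzed by Clarke and O'Donnell \cite{CO} and by Frauendiener and Klein \cite{FK}. A different option is to let the shells stick together. In this direction, Nolan \cite{Nol} constructed weak solutions with shocks, and the recent work of Smith \cite{Smi} continues dust by forming a thin shell at the crossing. The collisionless alternative is discussed among the further problems in \cite[\S1.5]{Smi}. We are not aware of an earlier existence and uniqueness theorem for it.

For regular distribution functions, Dafermos and Rendall \cite{DR1,DR2} ruled out singularities at positive area radius. Theorem \ref{thm:global} rests on their estimates. Andr\'easson and Rein \cite{AR} approximated the Oppenheimer--Snyder collapse, which has no shell crossing, by Einstein--Vlasov solutions.

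In the Newtonian case, measure solutions made of smooth streams are treated in \cite{BEH}. In one dimension, measure solutions exist globally \cite{ZM} but need not be unique \cite{MMZ}, and perturbative descriptions after shell crossing are given in \cite{Col,RFH}. Our uniqueness proof compares trajectories, as in Loeper \cite{Loe} and in the one-dimensional weak--strong estimate of Hauray \cite{Hau}. Both of these assume a bounded density. We also use that massive particles cross light rays transversally, as in Glassey--Schaeffer \cite{GS}, and a H\"older exponent which decreases in time, as in Bahouri--Chemin \cite{BC}.

\subsection{Organization of the paper}

In \S\ref{sec:apriori} we prove an estimate for the trajectories which is independent of the size of the density. Solutions are constructed in \S\ref{sec:const}, where Theorem \ref{thm:global} is also proved. Uniqueness and convergence are shown in \S\ref{sec:unique}. The appendices contain the proofs of two lemmas, one on the wave equations and one on the dust solution.

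\section{A Priori Estimate}\label{sec:apriori}

With $q=\log r$, the wave equations in \eqref{eq:EV} read
\begin{equation}\label{eq:wave}
\Box U=N+\avg{S},\qquad
N=\begin{pmatrix}e^{2\phi-2q}+q_+q_-\\-e^{2\phi-2q}-2q_+q_-\end{pmatrix},\qquad
S=e^{\phi-2q}\begin{pmatrix}\mu^{-1}-2\mu\\ \mu\end{pmatrix}.
\end{equation}
Along each shell we set $W_\pm(t)=Se^{\mp\chi}$. We remove the singular part of $U_\pm$ by defining
\begin{equation}\label{eq:H}
H_\pm(t,x)=U_\pm(t,x)-\int\mathbf 1_{\{\pm(X(t)-x)>0\}}W_\pm(t)\,d\nu .
\end{equation}
We also write
\[
n_t(x,\delta)=\nu\{|X(t)-x|\le\delta\},\qquad \omega(\delta)=\delta\log(e+1/\delta).
\]
On a triangle, we continue each shell with constant $\chi$ after it leaves, and we extend $U(t,\cdot)$ by its boundary values.

We call $(U,\nu)$ \emph{$K$-bounded} on a strip or a triangle if \eqref{eq:wave} and $\dot X=V$ hold, and if $|U|$, $|U_\pm|$, $|\chi|$, $|\dot\chi|$, $\ell$, the total mass and the height of the region are at most $K$. The equation for $\dot\chi$ is not assumed. The next lemma is proved in Appendix \ref{app:field}.

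\begin{lemma}\label{lem:field}
Let $(U,\nu)$ and $(\tilde U,\tilde\nu)$ be $K$-bounded on the same region. The following hold with $C=C(K)$.
\begin{enumerate}[label=(\alph*)]
\item If $\Lip H_\pm(0,\cdot)\le K$, then $\Lip H_\pm(t,\cdot)\le C$ for all $t$. In particular $U_\pm(t,\cdot)$ has one-sided limits, and we take their mean as its value. Then
\begin{equation}\label{eq:osc}
|U_\pm(t,x)-U_\pm(t,y)|\le C\big(\delta+n_t(x,\delta)\big)\quad\text{for }|x-y|\le\delta .
\end{equation}
\item Suppose that $|U-\tilde U|+|H_\pm-\tilde H_\pm|\le\kappa$ at time zero. Suppose also that, after removing mass at most $\kappa$ from each, $\nu$ and $\tilde\nu$ can be coupled so that $|X-\tilde X|\le\delta$ and $|\chi-\tilde\chi|+|\ell-\tilde\ell|\le\kappa$ on $[0,t]$. Then for almost every $x$,
\begin{equation}\label{eq:comp}
|U-\tilde U|(t,x)\le C(\kappa+\delta),\qquad |U_\pm-\tilde U_\pm|(t,x)\le C\big(\kappa+\delta+n_t(x,\delta)\big).
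\end{equation}
\end{enumerate}
\end{lemma}

In the rest of this section we ignore the constraints and work on the strip $[0,\eta]\times\bbR$. The shells have $\ell=0$ and are labeled by $a\in I$, where $I$ is a compact interval with $0<|I|\le1$, and $d\nu=m(a)\,da$. The data satisfy, for some $M\ge1$,
\begin{equation}\label{eq:data}
\begin{gathered}
\nrm{m}_{C^1}+\nrm{X_0'}_{C^1}+\nrm{\chi_0}_{C^2}\le M,\qquad \chi_0'\le-2/M,\qquad 0<X_0'\le\eta,\\
\nrm{U(0)}_{L^\infty}+\nrm{U_\pm(0)}_{L^\infty}+\Lip H_\pm(0)\le M .
\end{gathered}
\end{equation}
These conditions describe dust just before a crossing. The number $\eta\le1$ is small depending on $M$, and all constants depend only on $M$. In particular, they do not depend on the maximum of the density $m/X_0'$.

The unknown is $\xi=\chi_0-\chi$. We set $\gamma(t)=\frac12-\frac{t}{4\eta}\in[\frac14,\frac12]$ and
\[
\nrm{\xi}_*=M\nrm{\xi_a}_{L^\infty}+\sup_{t\le\eta}\ \operatorname*{ess\,sup}_{a\ne a'}\ \frac1{|a-a'|^{\gamma(t)}}\int_0^t|\xi_a(s,a)-\xi_a(s,a')|\,ds .
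\]
For a constant $A=A(M)$ to be fixed below, let
\[
\mathcal X=\{\xi\in C([0,\eta]\times I):\ \xi(0,\cdot)=0,\ |\xi_t|\le A,\ \nrm{\xi}_*\le1\}.
\]
This set is convex and compact, since $\nrm{\cdot}_*$ is lower semicontinuous under uniform convergence. Given $\xi\in\mathcal X$, we put $\chi=\chi_0-\xi$ and $X=X_0+\int_0^tV\,ds$. If $A\eta\le1$, then $|\chi|\le M+1$, $X$ is $C^1$, and
\begin{equation}\label{eq:X}
-C\le\rd_tX_a=V_a\le-c<0,\qquad |X_a|\le C\eta,\qquad |X_a(t,a)-X_a(t,a')|\le C|a-a'|^{\gamma(t)} .
\end{equation}

For these shells we solve \eqref{eq:wave} by iteration, among Lipschitz functions $U$ with the given $U(0)$ and $|U_\pm|\le A$. Such functions satisfy $|U|\le M+1$. The $\rd_\pm$ derivative of the next iterate is the sum of its initial value, the integral of $N$ along a light ray, and the $\nu$-integral of $W_\pm$ over the shells crossing that ray. It is therefore bounded by $C(M)+C(M,A)\eta$, and we fix $A=C(M)+1$. The iteration has Lipschitz constant $C\eta$ in the norm $\max_\pm\nrm{U_\pm}_{L^\infty}$. For small $\eta$ we obtain a solution $U$, to which Lemma \ref{lem:field} applies. The equation for $\dot\chi$ becomes $\xi=G[\xi]$, where
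\[
G[\xi](t,a)=\int_0^t(\phi_x+V\phi_t)(s,X(s,a))\,ds,\qquad |\rd_tG[\xi]|\le A .
\]

We shall estimate solutions of a regularized version of this equation. Fix a smooth probability density $\zeta$, supported in the interior of $I$, with $\nrm{\zeta'}_{L^1}\le C/|I|$. For $0<\eps<|I|/2$, let
\[
P_\eps F(a)=\int_IF(a_z)\zeta(z)\,dz,\qquad a_z=a+\frac{\eps}{|I|}(z-a).
\]
Then $|a_z-a|\le\eps$, and
\begin{equation}\label{eq:P}
\nrm{P_\eps F}_*\le\nrm{F}_*,\qquad \nrm{\rd_aP_\eps F}_{L^\infty}\le C\eps^{-1}\nrm{F}_{L^\infty},\qquad \nrm{P_\eps F}_*\le C_\eps\nrm{F}_{L^\infty}.
\end{equation}

\begin{proposition}\label{prop:apriori}
Suppose that $\xi\in\mathcal X$ satisfies $\xi=\theta P_\eps G[\xi]$ for some $\theta\in[0,1]$. Then $\nrm{G[\xi]}_*\le C\eta^{1/2}$, with $C$ independent of $\eps$ and $\theta$.
\end{proposition}

The proof occupies the remainder of this section. We begin with the averaging lemma.

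\begin{lemma}\label{lem:avg}
For all $\xi\in\mathcal X$, $a\in I$ and $\delta>0$,
\[
\int_0^\eta n_t(X(t,a),\delta)\,dt\le C\omega(\delta).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:X}, the function $t\mapsto X(t,a)-X(t,b)$ is monotone, with speed at least $c|a-b|$. By Fubini's theorem, the integral is at most $M\int_I\min\{1,2\delta/(c|a-b|)\}\,db\le C\omega(\delta)$.
\end{proof}

\subsection{A formula for the derivative}

Write $G=G[\xi]$. Suppose for a moment that $\phi$ is smooth in $x$. Then
\[
\frac{d}{ds}\int_0^{X(s,a)}\phi_t\,dx=(\phi_x+V\phi_t)(s,X(s,a))-\phi_x(s,0)+\int_0^{X(s,a)}\Box\phi\,dx .
\]
We apply this to the convolution of $\phi$ with an even mollifier in $x$, integrate in $s$, and remove the mollifier by dominated convergence. Let $N_1$ be the first component of $N$, and let $w(s,b)$ be the value of $e^{\phi-2q}\sech\chi$ on the shell $b$. The function $w$ is bounded and Lipschitz. Up to a function of $t$ alone, we get
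\[
G(t,a)=\Big[\int_0^{X(s,a)}\phi_t\,dx\Big]_{s=0}^{s=t}-\int_0^t\!\int_0^{X(s,a)}N_1\,dx\,ds+\int_I\Theta_b(t,a)\,m(b)\,db,
\]
where $\Theta_b(t,a)=\frac12\int_0^tw(s,b)\sgn(X(s,a)-X(s,b))\,ds$.

The quotient $(X(s,a)-X(s,b))/(a-b)$, understood as $X_a$ when $a=b$, is positive at $s=0$ and decreases at rate at least $c$. Let $t_{ab}\in(0,\eta]$ be its zero, with $t_{ab}=\eta$ if there is none. This \emph{crossing time} is continuous in $(a,b)$, and
\[
\Theta_b(t,a)=\sgn(a-b)\Big(\int_0^{\min\{t,t_{ab}\}}w(s,b)\,ds-\frac12\int_0^tw(s,b)\,ds\Big).
\]
For $a\ne b$ and $t_{ab}<\eta$, the implicit function theorem gives $\rd_at_{ab}=-X_a(t_{ab},a)/(V(t_{ab},a)-V(t_{ab},b))$. We set
\[
J(a,b)=\frac{w(t_{ab},b)\,X_a(t_{ab},a)}{|V(t_{ab},a)-V(t_{ab},b)|}.
\]
By Rolle's theorem, $X_a(t_{ab},\cdot)$ vanishes somewhere between $a$ and $b$. Hence \eqref{eq:X} gives
\begin{equation}\label{eq:J}
|J(a,b)|\le C\,\frac{\min\{\eta,|a-b|^{\gamma(t_{ab})}\}}{|a-b|}\le C\eta^{1/2}|a-b|^{-7/8}.
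\end{equation}
It follows that $\Theta_b(t,\cdot)$ is absolutely continuous on each side of $b$, with derivative $\mathbf 1_{\{t_{ab}<t\}}J(a,b)$. At $a=b$ it jumps by $\int_0^tw\sgn X_a\,ds$. Therefore $G_a=Q_1+Q_2+Q_3+Q_4$ almost everywhere, where
\begin{align*}
Q_1&=\big[\phi_tX_a\big]_{s=0}^{s=t},& Q_2&=-\int_0^tN_1X_a\,ds,\\
Q_3&=m(a)\int_0^tw\sgn X_a\,ds,& Q_4&=\int_I\mathbf 1_{\{t_{ab}<t\}}J(a,b)\,m(b)\,db .
\end{align*}
In $Q_1,Q_2,Q_3$, all functions are evaluated on the shell $a$. From \eqref{eq:X} and \eqref{eq:J} we obtain
\begin{equation}\label{eq:Lip}
|G_a|\le C\eta^{1/2}.
\end{equation}

\subsection{The H\"older estimate}

Fix $a\neq a'$, and put $\delta=|a-a'|$ and $L=\log(e/\delta)$. We write $DQ_j(s)=|Q_j(s,a)-Q_j(s,a')|$. It remains to prove that
\begin{equation}\label{eq:goal}
\int_0^tDQ_j(s)\,ds\le C\eta^{1/2}\delta^{\gamma(t)},\qquad j=1,\dots,4 .
\end{equation}
The choice of $\gamma$ allows us to lose one logarithm, because
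\begin{equation}\label{eq:loss}
\int_0^tL\,\delta^{\gamma(s)}\,ds\le5\eta\,\delta^{\gamma(t)} .
\end{equation}

By \eqref{eq:H} and \eqref{eq:data}, $\phi_t(0,X_0(a))$ is Lipschitz in $a$. Thus \eqref{eq:osc} and \eqref{eq:X} give
\[
DQ_1(s)\le C\delta^{\gamma(s)}+C\eta\,n_s(X(s,a),C\delta).
\]
Lemma \ref{lem:avg} and $\omega(\delta)\le C\delta^{1/2}$ yield \eqref{eq:goal} for $j=1$. The function $N_1$ also satisfies \eqref{eq:osc}, so the same argument gives $DQ_2(s)\le C\delta^{\gamma(s)}$.

If $X_a(\cdot,a)$ and $X_a(\cdot,a')$ have different signs at some time in $[0,s]$, then $|X_a(\cdot,a)|\le C\delta^{\gamma(s)}$ at that time. Since $\rd_tX_a\le-c$, such times have measure at most $C\delta^{\gamma(s)}$. Hence $DQ_3(s)\le C\delta^{\gamma(s)}$, and \eqref{eq:goal} holds for $j=2,3$.

We turn to $Q_4$. Let $\lambda$ be the distance from $b$ to the segment joining $a$ and $a'$. By \eqref{eq:J}, the labels with $\lambda<\delta$ contribute at most $C\delta^{\gamma(s)}$ to $DQ_4(s)$. Now fix $b$ with $\lambda\ge\delta$, so that $|a-b|,|a'-b|\in[\lambda,2\lambda]$. By symmetry we may assume that $\sigma:=t_{ab}\le\sigma':=t_{a'b}$. Only the case $\sigma<t$ contributes. By Rolle's theorem, $|X_a(\sigma,\cdot)|\le C\lambda^{\gamma(\sigma)}$ between $a$ and $a'$, so that
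\[
|X(\sigma,a')-X(\sigma,b)|=|X(\sigma,a')-X(\sigma,a)|\le C\delta\lambda^{\gamma(\sigma)} .
\]
The shells $a'$ and $b$ approach each other with speed at least $c\lambda$ until time $\sigma'$. Therefore
\begin{equation}\label{eq:gap}
\sigma'-\sigma\le C\delta\lambda^{\gamma(\sigma)-1}\le C\delta^{\gamma(\sigma)} .
\end{equation}
For $s\in(\sigma,\sigma']$, only one of the two indicator functions is nonzero. By \eqref{eq:J} and \eqref{eq:gap}, these times contribute at most $C\eta^{1/2}\delta^{\gamma(t)}$ to \eqref{eq:goal}, after integration in $b$.

Now let $s>\sigma'$, and write $\gamma=\gamma(s)$ and $\Lambda=\lambda+\eps$. To compare $J(a,b)$ with $J(a',b)$, we need the change of the relative velocity $Z=V(\cdot,a)-V(\cdot,b)$ between the two crossings. We claim that
\begin{equation}\label{eq:Z}
|Z(\sigma')-Z(\sigma)|\le CL\lambda\min\Big\{\Lambda^\gamma,\ \frac{\delta\lambda^{\gamma-1}}{\Lambda}\Big\}.
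\end{equation}
This is the only place where the equation for $\xi$ is used. We have
\[
|\dot Z|\le C\lambda+|P_\eps G_t(a)-P_\eps G_t(b)| .
\]
By \eqref{eq:P} and $|G_t|\le A$, the right side is at most $C\lambda/\Lambda$. Together with \eqref{eq:gap}, this gives the second bound in \eqref{eq:Z}.

For the first bound, recall that $X_a(\sigma,\cdot)$ has a zero between $a$ and $b$. By \eqref{eq:X} and \eqref{eq:gap}, during $[\sigma,\sigma']$ we have $|X_a|\le C\Lambda^\gamma$ at all labels within distance $\eps$ of the segment joining $a$ and $b$. Thus the shells $a_z$ and $b_z$ stay within distance $\varrho=C\lambda\Lambda^\gamma$ of each other. By \eqref{eq:osc} and Lemma \ref{lem:avg},
\[
\int_\sigma^{\sigma'}|G_t(\cdot,a_z)-G_t(\cdot,b_z)|\le C\lambda(\sigma'-\sigma)+C\omega(\varrho)\le CL\lambda\Lambda^\gamma .
\]
Averaging in $z$ proves \eqref{eq:Z}.

The numerators of $J(a,b)$ and $J(a',b)$ are $O(\lambda^\gamma)$, and they differ by $O(\delta^\gamma)$ because of \eqref{eq:X} and \eqref{eq:gap}. The denominators are at least $c\lambda$, and they differ by at most $C\delta+|Z(\sigma')-Z(\sigma)|$. Put $y=\lambda\Lambda$. Since $\delta\le\lambda$ and $\lambda^{2\gamma-1}/\Lambda\le y^{\gamma-1}$, we obtain
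\[
|J(a,b)-J(a',b)|\le\frac{C}{\lambda}\Big(\delta^\gamma+L\min\{y^\gamma,\delta y^{\gamma-1}\}\Big).
\]
We integrate over $\delta\le\lambda\le1$, using $d\lambda/\lambda\le dy/y$ in the second term. The result is at most $CL\delta^{\gamma(s)}$, and \eqref{eq:loss} gives \eqref{eq:goal} for $j=4$. Together with \eqref{eq:Lip}, this proves Proposition \ref{prop:apriori}. \qed

\section{Construction of Solution}\label{sec:const}

\subsection{The evolution equations}\label{sec:local}

We first solve \eqref{eq:EV} for data satisfying \eqref{eq:data}. We fix $\eta=\eta(M)$ so small that $C\eta^{1/2}\le1$ in Proposition \ref{prop:apriori}.

If $\xi,\tilde\xi\in\mathcal X$ and $|\xi-\tilde\xi|\le\delta$, then \eqref{eq:osc}, \eqref{eq:comp} and Lemma \ref{lem:avg} give $|G[\xi]-G[\tilde\xi]|\le C\omega(\delta)$. By \eqref{eq:P}, the map
\[
\xi\mapsto\frac{P_\eps G[\xi]}{\max\{1,\nrm{P_\eps G[\xi]}_*\}}
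\]
is therefore continuous from $\mathcal X$ to itself. Schauder's theorem gives a fixed point $\xi^\eps$. At this point the denominator equals $1$ by Proposition \ref{prop:apriori}, so $\xi^\eps=P_\eps G[\xi^\eps]$. By \eqref{eq:Lip}, $|\xi^\eps-G[\xi^\eps]|\le C\eps$. Any limit point $\xi\in\mathcal X$ as $\eps\to0$ satisfies $\xi=G[\xi]$, and so solves \eqref{eq:EV} on $[0,\eta]\times\bbR$.

We record two properties of this solution. First, letting $\delta\to0$ in Lemma \ref{lem:avg} shows that for each $a$, the functions $U_\pm(t,\cdot)$ are continuous at $X(t,a)$ for almost every $t$. By mollification in $x$, the chain rule $\frac d{dt}\phi(t,X)=\phi_t+V\phi_x$ holds almost everywhere along each shell.

Second, for each $a$ the function $X_a(\cdot,a)$ vanishes at most once. Hence, for almost every $t$, we have $X_a(t,\cdot)\neq0$ almost everywhere, and the image of $\nu$ under $X(t,\cdot)$ is absolutely continuous. Lemma \ref{lem:field}(a) and \eqref{eq:wave} then give $U\in W^{2,1}_{loc}$.

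\subsection{Passing through the crossing}\label{sec:glue}

The following lemma, proved in Appendix \ref{app:dust}, lets us apply this construction to dust.

\begin{lemma}\label{lem:dust}
Let $\{\tau_*\}\times I_*$ be a first shell crossing. Then $t,x,\chi,U,U_\pm$ extend to smooth functions of $(\tau,a)$ near $\mathcal P$. Near $\{\tau_*\}\times I_*$, the pair $(t,a)$ is a smooth coordinate system. In these coordinates, $X_a=0$ and $\chi_a<0$ on $\{t_p\}\times I_*$.
\end{lemma}

Rescale the label so that $|I_*|<1$, and take $t_1<t_p$. The compact set $\overline{\Delta_p}\cap\{t\le t_1\}$ lies in the region where the dust is smooth. So does $\overline{\Delta_{p'}}\cap\{t\le t_1\}$, if $p'\in\Delta$ lies directly above $p$ and is close enough to it. Let $I$ be the interval of labels which meet the slice $\overline{\Delta_{p'}}\cap\{t=t_1\}$. As $t_1\to t_p$, with $p'$ chosen accordingly close to $p$, the interval $I$ shrinks to $I_*$.

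We take the values of the dust on this slice as new data. Outside the slice, we extend $U_t$ by constants and let $U_x$ go linearly to zero over a unit length. By Lemma \ref{lem:dust}, the dust is $K$-bounded up to time $t_1$, with $K$ independent of $t_1$. Lemma \ref{lem:field}(a) therefore bounds $\Lip H_\pm(t_1)$ uniformly. By Lemma \ref{lem:dust} again, the other conditions in \eqref{eq:data} involving $M$ hold with $M$ independent of $t_1$, and $\max_IX_a(t_1,\cdot)\to0$. We fix $t_1$ so that $0<X_a(t_1,\cdot)\le\eta(M)$ on $I$.

The slice has length at most $\eta$. Hence the solution from \S\ref{sec:local} covers $\Delta_{p'}\cap\{t\ge t_1\}$. Joining it to the dust at $t=t_1$, we obtain a Lipschitz solution of \eqref{eq:EV} on $\Delta_{p'}$ with $U\in W^{2,1}$.

It remains to verify \eqref{eq:C}. Put $\Sigma=e^\phi\avg{1}$ and $\Sigma_+=e^\phi\avg{e^{-2\chi}}$. Along a shell,
\[
\frac d{dt}=\frac{\sech\chi}{2}\big(e^{\chi}\rd_++e^{-\chi}\rd_-\big),\qquad \frac{d}{dt}e^{\phi-\chi}=e^{\phi}\phi_+\sech\chi .
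\]
We multiply the second identity by a test function, integrate by parts in $t$, and integrate in $\nu$. This gives
\[
\rd_-\Sigma_++\rd_+\Sigma=2\phi_+\Sigma .
\]
The left side of \eqref{eq:C} with the upper sign is $\mathcal C=\rd_+(rr_+)-r_+^2-2\phi_+rr_++\Sigma_+$. For $\ell=0$, the system \eqref{eq:EV} gives $\rd_-(rr_+)=\Sigma-e^{2\phi}$ and $\rd_-r_+=-r\Box\phi$. The product rule is valid in $W^{1,1}\cap L^\infty$, so
\[
\rd_-\mathcal C=\rd_+\Sigma-2\phi_+e^{2\phi}+2rr_+\Box\phi-2rr_+\Box\phi-2\phi_+(\Sigma-e^{2\phi})+\rd_-\Sigma_+=0 .
\]
Since $\mathcal C=0$ for $t<t_1$, it vanishes on $\Delta_{p'}$. The other constraint follows by reflecting $x$. We have thus constructed a weak solution on $\Delta_{p'}$.

\subsection{Continuation up to zero radius}\label{sec:global}

We use local existence \cite{CB} and the extension principle of Dafermos and Rendall \cite{DR2} in the following form. Smooth data on $B$ with compactly supported $f_0$, satisfying the constraints, have a maximal smooth development on a relatively open union of triangles $\mathcal Q\subset\Delta$. Suppose that $z\in\Delta$ and $\overline{\Delta_z}\setminus\{z\}\subset\mathcal Q$. If $r$ and $1/r$ are bounded on $\Delta_z$ and $\iint_{\Delta_z}e^{2\phi}<\infty$, then $z\in\mathcal Q$.

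We also need to know that their bounds do not involve the density, so we recall the argument.

\begin{lemma}\label{lem:DR}
Consider a smooth solution on $\overline{\Delta_z}$, $z\in\Delta$, with $r\ge r_0>0$. Suppose that at $t=0$ we have $r_-\le-1/M$, and that $|U|,|U_\pm|,|\chi|,\ell$ and the total mass are at most $M$. Then $r_-<0$, and the solution is $K$-bounded with $K=K(M,r_0,|B|)$.
\end{lemma}

\begin{proof}
By \eqref{eq:C}, $\rd_-(e^{-2\phi}r_-)\le0$. Hence $r_-\le-ce^{2\phi}$, and integration along ingoing rays bounds $r$ and $\iint e^{2\phi}$. Since $\Sigma=e^\phi\avg{\mu}\ge0$, d'Alembert's formula for $r^2$ bounds $\iint\Sigma$. Integrating the equation for $r^2$ along light rays, we get $|r_\pm(t,x)|\le k_\pm(x\pm t)$ with $\nrm{k_\pm}_{L^1}\le C$. Therefore $r_+r_-$ and $\Box\phi$ are bounded in $L^1$. It follows that $|\phi|\le C$ and, after enlarging $k_\pm$, that $|U_\pm(t,x)|\le k_\pm(x\pm t)$. With $\psi=\phi+\log\mu$, we have
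\begin{equation}\label{eq:force}
\dot\chi=-\frac{1+V}2\psi_++\frac{1-V}2\psi_-,\qquad \psi_\pm=\phi_\pm-(1-\mu^{-2})q_\pm .
\end{equation}
Since $|\frac d{dt}(X\pm t)|=1\pm V$, this gives $\int|\dot\chi|\,dt\le C$. Thus $\chi$ is bounded, and so is the integral of $\Sigma$ along every light ray. The wave equations now bound first $r_\pm$ and then $\phi_\pm$ pointwise, and \eqref{eq:force} bounds $\dot\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
We approximate the dust data. We keep $\phi$, $\phi_t$ and the distribution of mass in $x$, and we spread $(\chi,\ell)$ smoothly over a set of size $1/k$ in $\{\ell>0\}$. Since $\rd_\pm r_\pm=\Box r\pm2\rd_xr_\pm$, the constraints are ordinary differential equations in $x$ for $(r,r_+,r_-)$. We solve them with the dust values at one point. For large $k$ the solutions exist on $B$ and converge in $C^1$. The resulting data satisfy the assumptions of Lemma \ref{lem:DR} uniformly, and $\Lip H^k_\pm(0)\le C$.

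Define $\rho^k(z)=\min_{\overline{\Delta_z}}r^k$ for $z\in\mathcal Q^k$, and $\rho^k=0$ elsewhere in $\Delta$. Since $r^k_-<0$, the minimum is attained on the outgoing ray through $z$. Lemma \ref{lem:DR} and the extension principle, applied at an earliest point of $\overline{\Delta_z}\setminus\mathcal Q^k$, show that $\inf_{\Delta_z}r^k=0$ at each boundary point $z$ of $\mathcal Q^k$ in $\Delta$. Hence $\rho^k$ is continuous. By Lemma \ref{lem:DR}, for each $r_0>0$ the functions $\max\{\rho^k,r_0\}$ are uniformly Lipschitz. A subsequence of $\rho^k$ therefore converges uniformly to some $\rho$, and we set $\mathcal D=\{\rho>0\}$.

On a triangle with apex in $\mathcal D$, the solutions are uniformly $K$-bounded for large $k$. By Lemma \ref{lem:field}(a) and \eqref{eq:wave}, $U^k_\pm$ is bounded in $BV$. We regard $\nu^k$ as a measure on a fixed compact set of curves. After a diagonal extraction, $U^k\to U$ uniformly, $U^k_\pm\to U_\pm$ boundedly and almost everywhere, and $\nu^k\to\nu$ weakly. This suffices to pass to the limit in \eqref{eq:wave}, with its initial data, and in \eqref{eq:C}.

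Every curve in the support of $\nu$ is a uniform limit of shells $(X^k,\chi^k,\ell^k)$, and $\ell^k\to0$. By \eqref{eq:force},
\[
\dot\chi^k=F^k(t,X^k)+o(1),\qquad F^k(t,x)=-\frac{1+V(t)}2\phi^k_+(t,x)+\frac{1-V(t)}2\phi^k_-(t,x).
\]
The first component of $S$ is negative. So \eqref{eq:H} and Lemma \ref{lem:field}(a) show that $F^k(t,x)-Cx$ is nonincreasing in $x$. For almost every $t$, $F^k(t,\cdot)$ converges almost everywhere to the corresponding function $F(t,\cdot)$. By monotonicity, all limit points of $F^k(t,X^k(t))$ lie between the one-sided limits of $F(t,\cdot)$ at $X(t)$. By Fatou's lemma, so does the weak limit $\dot\chi(t)$. Thus we have a weak solution on $\mathcal D$.

Finally, for $z\in\mathcal D$, the number $\rho(z)$ is the minimum of $r$ on the outgoing ray up to $z$. It tends to zero if the ray approaches a point of $\Delta\setminus\mathcal D$.
\end{proof}

\section{Uniqueness of Solution}\label{sec:unique}

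Uniqueness and convergence both follow from one stability estimate. We say that two sets of data are \emph{$\eps$-close} if $|U-\tilde U|+|U_\pm-\tilde U_\pm|\le\eps$ on the base, and if, after removing mass at most $\eps$ from each, $f_0$ and $\tilde f_0$ have a coupling which moves points by at most $\eps$.

\begin{proposition}\label{prop:stab}
Let $(U,\nu)$ be the solution from \S\ref{sec:glue}, restricted to a triangle contained in $\Delta_{p'}$, possibly cut off at some time. Let $(\tilde U,\tilde\nu)$ be a $K$-bounded weak solution on the same set with $\eps$-close data, $0<\eps\le1$. Then, after removing mass at most $\eps$, the shells can be coupled so that for all $t$,
\[
|X-\tilde X|+|\chi-\tilde\chi|+\nrm{(U-\tilde U)(t)}_{L^\infty}+\nrm{(U_\pm-\tilde U_\pm)(t)}_{L^1}\le C\eps^\alpha .
\]
The constants $C,\alpha>0$ depend only on $K$ and $(U,\nu)$.
\end{proposition}

\begin{proof}
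We lift the coupling of the data to the shells, by disintegrating $\nu$ and $\tilde\nu$ with respect to their initial values. Set
\[
\kappa(t)=\eps+\sup_{s\le t}\operatorname{ess\,sup}|\chi(s)-\tilde\chi(s)|,\qquad \delta(t)=\eps+\int_0^t\kappa(s)\,ds,
\]
where the essential supremum is over coupled pairs. Then $|X-\tilde X|\le\delta(t)$ on $[0,t]$. The dust data have bounded density, so $|H_\pm-\tilde H_\pm|\le C\eps$ at time zero. Hence Lemma \ref{lem:field}(b) applies. Lemma \ref{lem:field}(a) applies to $U$.

Fix $t$ and a coupled pair, and write $\delta=\delta(t)$. The shell $X$ crosses the sides of the triangle transversally, so it spends time at most $C\delta$ within distance $3\delta$ of them. These times contribute at most $C\delta$ to $\chi-\tilde\chi$. When $X$ is farther outside, both shells have left and $\dot\chi=\dot{\tilde\chi}=0$.

Let $E$ be the set of the remaining times $s\le t$. For $s\in E$ and almost all $y,y'$ within distance $2\delta$ of $X(s)$, the bounds \eqref{eq:osc} and \eqref{eq:comp} give
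\[
|(U,U_\pm)(s,y)-(\tilde U,\tilde U_\pm)(s,y')|\le C\big(\kappa(s)+\delta+n_s(X(s),3\delta)\big).
\]
By the definition of a weak solution, the same bound holds for $|\dot\chi(s)-\dot{\tilde\chi}(s)|$ almost everywhere in $E$. Only the mass distribution of the first solution appears here. Its density is bounded for $s\le t_1$, and Lemma \ref{lem:avg} applies for $s\ge t_1$. Thus $\int_En_s(X(s),3\delta)\,ds\le C\omega(\delta)$, and
\[
\delta'(t)=\kappa(t)\le2\eps+C\int_0^t\kappa(s)\,ds+C\omega(\delta(t))\le C\omega(\delta(t)).
\]
Integrating, we get $\delta(t)\le C\eps^{\exp(-Ct)}$, and so $\kappa+\delta\le C\eps^\alpha$ for some $\alpha>0$. The bounds for $U$ follow from \eqref{eq:comp} and $\int n_t(x,\delta)\,dx\le C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence and $W^{2,1}$ regularity were shown in \S\ref{sec:glue}. Equal data are $\eps$-close for every $\eps$, so Proposition \ref{prop:stab} gives uniqueness. By Lemma \ref{lem:dust}, the dust is a weak solution on $\Delta_p$, and so it agrees there with our solution.

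In particular, for $a_*\in I_*$, continuity gives $X(t_p,a_*)=x_p$ and $X_a(t_p,a_*)=0$. For $t$ slightly larger than $t_p$, the point $(t,X(t,a_*))$ lies in $\Delta_{p'}$, and $X_a(t,a_*)<0$ by \eqref{eq:X}. The shells at the left and right ends of $I$ have left $\Delta_{p'}$ through its left and right sides. Hence $X(t,\cdot)$ takes each value near $X(t,a_*)$ at least three times. The velocities differ because $V_a<0$. This proves (i).

For (ii), weak convergence and Strassen's coupling theorem \cite{Str} show that the data are $\eps_k$-close on the base of $\Delta_{p'}$, with $\eps_k\to0$. They satisfy the assumptions of Lemma \ref{lem:DR} uniformly for large $k$. Let $2r_0=\inf_{\Delta_{p'}}r>0$. As long as the $k$-th solution exists on $\overline{\Delta_{p'}}$ with $r^k\ge r_0$, it is $K$-bounded with $K$ independent of $k$. For large $k$, Proposition \ref{prop:stab} improves the lower bound to $r^k\ge\frac32r_0$. By continuity and the extension principle, the solution exists on all of $\Delta_{p'}$. The convergence follows from Proposition \ref{prop:stab} and the uniform bound on $U^k_\pm$.
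\end{proof}

\appendix

\section{Proof of the Field Estimates}\label{app:field}

\begin{proof}[Proof of Lemma \ref{lem:field}]
We have $\rd_\mp\mathbf 1_{\{\pm(X-x)>0\}}=(1\pm V)\delta_{x=X}$ and $(1\pm V)e^{\mp\chi}=\sech\chi$. So \eqref{eq:wave} is equivalent to
\[
\rd_\mp H_\pm=N-\int\mathbf 1_{\{\pm(X-x)>0\}}\dot W_\pm\,d\nu .
\]
The right side is bounded. Hence $H_\pm$ is Lipschitz along almost every ray $s\mapsto x\pm(t-s)$, which defines the traces of $H_\pm$ and $U_\pm$ on each slice.

Let $\sigma\in[0,t]$ be the time at which a given shell is closest to this ray. Along the ray, the indicator function equals $1$ on $(\sigma,t)$ and $0$ on $(0,\sigma)$. Therefore
\begin{equation}\label{eq:rep}
H_\pm(t,x)=H_\pm(0,x\pm t)+\int_0^tN(s,x\pm(t-s))\,ds+\int\big(W_\pm(\sigma)-W_\pm(t)\big)\,d\nu .
\end{equation}
Since $|V|\le\tanh K<1$, moving the shell or the ray by at most $\delta$ changes $\sigma$ by at most $C\delta$. For the same reason,
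\begin{equation}\label{eq:ray}
\int_0^tn_s(x\pm(t-s),\delta)\,ds\le C\delta .
\end{equation}

For (a), fix $\delta>0$ and let $e(t)=\sum_\pm\nrm{H_\pm(t,\cdot+\delta)-H_\pm(t,\cdot)}_{L^\infty}$, over pairs of points in the region. By \eqref{eq:H},
\[
|N(s,y+\delta)-N(s,y)|\le C\big(\delta+e(s)+n_s(y,\delta)\big).
\]
Since $W_\pm$ is Lipschitz in time, \eqref{eq:rep} and \eqref{eq:ray} give $e(t)\le C\delta+C\int_0^te$. Hence $e\le C\delta$, and \eqref{eq:osc} follows from \eqref{eq:H}.

For (b), let $e(s)=\sum_\pm\nrm{(H_\pm-\tilde H_\pm)(s)}_{L^\infty}$ and $d(s)=\sup_{s'\le s}\nrm{(U-\tilde U)(s')}_{L^\infty}$, for $s\le t$. Coupled shells satisfy $|W_\pm-\tilde W_\pm|\le C(\kappa+\delta+d(s))$ on $[0,s]$. Their indicator functions in \eqref{eq:H} differ only if $|X-x|\le\delta$. The removed shells contribute at most $C\kappa$. Thus
\begin{equation}\label{eq:diff}
|U_\pm-\tilde U_\pm|(s,x)\le e(s)+C\big(\kappa+\delta+d(s)+n_s(x,\delta)\big).
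\end{equation}
We integrate this along light rays and use \eqref{eq:ray}, and we also insert it into \eqref{eq:rep}. This gives
\[
d(s)\le C(\kappa+\delta)+C\int_0^s(e+d),\qquad e(s)\le C\big(\kappa+\delta+d(s)\big)+C\int_0^s(e+d).
\]
By Gronwall's inequality $e+d\le C(\kappa+\delta)$, and \eqref{eq:diff} yields \eqref{eq:comp}.
\end{proof}

\section{Dust near a Shell Crossing}\label{app:dust}

\begin{proof}[Proof of Lemma \ref{lem:dust}]
In the coordinates $(\tau,a)$, the functions $u=t-x$ and $v=t+x$ solve
\[
u_a+Yu_\tau=0,\qquad v_a-Yv_\tau=0 .
\]
These transport equations have smooth coefficients also where $Y\le0$. The characteristics through points near $\mathcal P$ meet $B$ transversally. Hence $u,v$ are smooth near $\mathcal P$, with $u_\tau,v_\tau>0$, and both are constant on $\{\tau_*\}\times I_*$. Since $du\,dv=u_\tau v_\tau(d\tau^2-Y^2da^2)$, we have $v_\tau=e^{\chi-\phi}$ and $u_\tau=e^{-\chi-\phi}$. So $\phi$ and $\chi$ are smooth.

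Differentiating the transport equations in $\tau$ gives
\[
\rd_a(\chi-\phi)=Y_\tau+Y\rd_\tau(\chi-\phi),\qquad \rd_a(\chi+\phi)=Y_\tau-Y\rd_\tau(\chi+\phi).
\]
Thus $\phi_a=-Y\chi_\tau$. Where $Y>0$, we have $\rd_\pm=e^{\phi\mp\chi}(\rd_\tau\pm Y^{-1}\rd_a)$. Using $R_a=\Gamma Y$, we find that
\[
\phi_\pm=e^{\phi\mp\chi}(\phi_\tau\mp\chi_\tau),\qquad r_\pm=e^{\phi\mp\chi}(R_\tau\pm\Gamma)
\]
are smooth as well. Since $t_\tau=e^{-\phi}\cosh\chi>0$, we may use $(t,a)$ as coordinates. In them,
\[
X_a=Ye^{-\phi}\sech\chi,\qquad \chi_a\sech^2\chi=\rd_tX_a .
\]

It remains to show that $Y_\tau(\tau_*,a)<0$ for $a\in I_*$. Since $Y>0$ just before $\tau_*$, this derivative is nonpositive. Suppose that it vanishes. Then \eqref{eq:LTB} and $m\ge0$ give, for $\tau<\tau_*$ close to $\tau_*$,
\[
0<Y(\tau)=\int_\tau^{\tau_*}(s-\tau)\Big(\frac{2\mathcal M}{R^3}Y-\frac m{R^2}\Big)\,ds\le C\int_\tau^{\tau_*}Y(s)\,ds .
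\]
Gronwall's inequality forces $Y(\tau)=0$, a contradiction.
\end{proof}

\end{document}
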